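\documentclass[10pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\mean}[1]{\langle #1\rangle}

\begin{document}

\title{Local Limit Theorem for Random Walks on Higher Rank Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an irreducible cocompact lattice in a semisimple Lie group $G$ of real rank at least three. We prove a local limit theorem, with the exponent that Bougerol found for $G$, for explicit open sets of finitely supported symmetric probability measures on $\Gamma$. These appear to be the first local limit theorems on irreducible lattices in real Lie groups of higher rank. The proof factorizes the transition operator at the top of its spectrum. It rests on a Littlewood--Paley estimate showing that low frequencies on the symmetric space barely interact with the lattice.
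\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mu$ be a probability measure on a countable group $\Gamma$. The local limit problem asks for the asymptotics of $\mu^{*n}(\gamma)$ as $n\to\infty$. Suppose that $\Gamma$ is non-amenable and that $\mu$ is symmetric, aperiodic and supported on a finite generating set. Then the exponential rate of decay is $\sigma=\|\lambda_\Gamma(\mu)\|<1$, where $\lambda_\Gamma$ is the regular representation, and the problem is to find the subexponential correction. It is a multiple of $n^{-3/2}$ on free groups \cite{Lal}, on cocompact Fuchsian groups \cite{GL} and on all non-elementary hyperbolic groups \cite{Gou}. On free products other exponents occur, and they may depend on $\mu$ \cite{Car}.

Now let $G$ be a non-compact connected semisimple Lie group with finite center, of real rank $d$ and with $p$ positive indivisible roots. Set $\ell=2p+d$. For non-degenerate spread out measures on $G$ with a second moment, Bougerol \cite{Bou} proved a local limit theorem with correction $n^{-\ell/2}$. Kogler \cite{Kog} obtained the same asymptotics on the symmetric space for certain finitely supported measures that generate dense subgroups.

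For discrete subgroups much less is known. In the introduction of \cite{Gou}, Gou\"ezel records the conjecture that random walks on cocompact lattices have the exponent of the ambient group, and describes the question as essentially open. In rank one $\ell=3$, and \cite{Gou} confirms this for symmetric measures. The higher rank cases that we know of come from exact symmetries: product measures on products of rank one lattices, and isotropic walks on affine buildings \cite{CW,Par}. To our knowledge, no local limit theorem was available for any finitely supported generating measure on an irreducible lattice in a real group of higher rank. In this paper we prove the conjectured asymptotics on every irreducible cocompact lattice of rank at least three, for open sets of measures.

To state the result, let $K<G$ be a maximal compact subgroup, let $X=G/K$ with origin $o$, and write $|g|$ for the distance from $o$ to $g.o$. Let $\rho_0$ be the quasi-regular representation of $G$ on $L^2(\Omega)$, where $\Omega$ is the Furstenberg boundary, and let $\Xi(g)=\langle\rho_0(g)1,1\rangle$ be the Harish-Chandra function. Denote by $q_t>0$ the heat kernel of $X$, viewed as a function on $G$ and scaled so that its spherical transform is $e^{-t|r|^2}$. For $R\ge1$ put
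\[
\beta_R(g)=R^{-\ell}\,(1+|g|/R)^{-\ell-3}\,\Xi(g).
\]
One has $q_{R^2}\le C\beta_R$ with $C$ independent of $R$ (Lemma~\ref{multipliers}).

\begin{theorem}[Local limit theorem]\label{main}
Let $G$ be a connected semisimple Lie group with finite center, no compact factors and real rank $d\ge3$. Let $\Gamma<G$ be an irreducible cocompact lattice. There are $\eps_0>0$ and $R_*\ge2$ with the following property. Let $\mu$ be a finitely supported symmetric probability measure on $\Gamma$ such that, for some $R\ge R_*$ and $c_0>0$,
\begin{equation}\label{hyp}
|c_0\,\mu(\gamma)-q_{R^2}(\gamma)|\le\eps_0\,\beta_R(\gamma)\qquad\text{for all }\gamma\in\Gamma .
\end{equation}
Write $\sigma=\|\lambda_\Gamma(\mu)\|$. Then there are $c_\mu>0$ and a continuous function $\eta_0:\Omega\to[\frac12,\frac32]$ with $\rho_0(\mu)\eta_0=\sigma\eta_0$ such that for every $\gamma\in\Gamma$,
\begin{equation}\label{LLT}
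\lim_{n\to\infty}\frac{n^{\ell/2}}{\sigma^n}\,\mu^{*n}(\gamma)=c_\mu\,\langle\rho_0(\gamma)\eta_0,\eta_0\rangle>0 .
\end{equation}
\end{theorem}

Examples are obtained by truncating the heat kernel and changing each weight by a small relative amount.

\begin{corollary}\label{examples}
For $G$ and $\Gamma$ as above there are $A,\eps_1>0$ such that the following holds. Let $R\ge R_*$ and let $w:\Gamma\to[1-\eps_1,1+\eps_1]$ be any function with $w(\gamma^{-1})=w(\gamma)$. Then the probability measure proportional to
\[
w(\gamma)\,q_{R^2}(\gamma)\,1_{\{|\gamma|\le AR\}}
\]
satisfies \eqref{LLT}. In particular, for every large $t$, \eqref{LLT} holds on a non-empty open subset of the simplex of symmetric probability measures on $\{\gamma\in\Gamma:|\gamma|\le t\}$.
\end{corollary}

For instance, on a cocompact lattice in $\mathrm{SL}_m(\R)$ with $m\ge4$ these walks satisfy $\mu^{*n}(e)\sim C\sigma^nn^{-(m^2-1)/2}$.

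We do not prove the conjecture for all measures. The argument is perturbative, and it leaves open whether the exponent can change for measures far from \eqref{hyp}. It does not cover rank two or non-uniform lattices.

The limit in \eqref{LLT} has the same form as in \cite{Kog}, where it is derived from quasicompactness of $S_0=\rho_0(\mu)$. That property is not available on a lattice. Indeed, if $G$ has trivial center, the reduced $C^*$-algebra of $\Gamma$ is simple \cite{BCH}. Since $\rho_0|_\Gamma$ is weakly contained in $\lambda_\Gamma$, the norm of $S_0$ then equals its essential norm. We instead show by averaging that each Littlewood--Paley piece of an operator is small, which resembles the proof of quasicompactness in \cite{Kog}. We do this at the \emph{low} frequencies of $X$.

Call a kernel $F$ on $X\times X$ \emph{periodic} if it is invariant under the diagonal action of $\Gamma$, and \emph{centered} if its average over $\Gamma\backslash G$ vanishes. The norm $\|F\|_R$, defined in \eqref{norm}, dominates the operator norm and penalizes jumps longer than $R$. For a Schwartz symbol $m$, let $m^R$ be the Fourier multiplier $m(Rr)$ on $X$.

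\begin{theorem}[Decorrelation at low frequencies]\label{decor}
Let $G$ and $\Gamma$ be as in Theorem~\ref{main} and let $m_1,m_2$ be Schwartz symbols. For every centered periodic kernel $F$ and all $1\le R\le R'$,
\[
\|m_1^{R'}F\,m_2^{R'}\|_{R'}\le C\,(R/R')^{5/2}\,\|F\|_R ,
\]
where $C$ depends only on $G$, $\Gamma$ and finitely many Schwartz seminorms of $m_1$ and $m_2$.
\end{theorem}

What matters is that $5/2>2$. At frequency $1/R'$ the lattice is then felt less than the Laplacian, which has size $1/R'^2$ there.

Section~\ref{secnot} contains notation, an outline and a comparison with earlier work. Section~\ref{secprelim} collects preliminary results. In Section~\ref{secllt} we deduce Theorem~\ref{main} and Corollary~\ref{examples} from Theorem~\ref{decor}, which is proved in Section~\ref{secdecor}.

\section{Notation and Outline}\label{secnot}

\subsection{Notation}

The groups $G$ and $\Gamma$ are as in Theorem~\ref{main}. The constants $C,c>0$ may change from line to line. They, and the constants implied by $\ll$, $\asymp$ and $O(\cdot)$, depend only on $G$ and $\Gamma$ unless we say otherwise. Haar measure on $G$ is normalized so that $\Gamma\backslash G$ has mass one, and $K$ carries its Haar probability measure.

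The Killing form and the Cartan involution give an inner product on $\mathfrak g$. It induces a metric $\dist$ on $G$ that is left $G$-invariant and right $K$-invariant, and $\dist(g\xi g^{-1},e)\le\|\Ad g\|\dist(\xi,e)$. We write the Iwasawa decomposition as $g\in\kk(g)e^{\hh(g)}N$ with $\kk(g)\in K$ and $\hh(g)\in\fa$. Let $M$ be the centralizer of $\fa$ in $K$, so that $\Omega=K/M$, and let $\bar N$ be opposite to $N$. Let $\fa^+$ be the closed Weyl chamber, $\alpha_1,\dots,\alpha_d$ the simple roots, and $\delta$ the half sum of the positive roots with multiplicities. Products $\prod_\alpha$ run over the $p$ positive indivisible roots. The Cartan projection $\kappa(g)\in\fa^+$ satisfies $|g|=|\kappa(g)|$. In the coordinates $g=ke^Hk'$, Haar measure is $J(H)\,dk\,dH\,dk'$ with $J(H)\ll e^{2\delta(H)}$.

Define $H_i\in\fa^+$ by $\alpha_j(H_i)=\delta_{ij}$. Let $K_i\supset M$ be the centralizer of $H_i$ in $K$, let $\bar{\mathfrak n}_i$ be the sum of the negative eigenspaces of $\operatorname{ad}H_i$, and let $\bar N_i=\exp\bar{\mathfrak n}_i$. The group $\bar N_i$ is normal in $\bar N$ and is normalized by $K_i$.

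Bi-$K$-invariant functions are called \emph{radial}. We use the following standard facts \cite{GV,Hel}. The spherical functions are $\phi_r(g)=\int_Ke^{-(\delta+ir)\hh(g^{-1}k)}dk$ for $r\in\fa^*$, and $\phi_0=\Xi$. We have
\begin{equation}\label{xi}
\int_K\Xi(gkh)\,dk=\Xi(g)\Xi(h),\qquad\Xi(g^{-1})=\Xi(g),\qquad\Xi(hgh')\le e^{C(|h|+|h'|)}\Xi(g),
\end{equation}
and by \cite{An1},
\begin{equation}\label{anker}
\Xi(e^H)\ll e^{-\delta(H)}\prod_\alpha(1+\alpha(H))\qquad(H\in\fa^+).
\end{equation}
It follows that for $R,\tau\ge1$,
\begin{equation}\label{volume}
\int_{|g|\le R}\Xi^2\,dg\ll R^\ell,\qquad\int_{|g|\le R,\ \min_i\alpha_i(\kappa(g))\le\tau}\Xi^2\,dg\ll(\tau/R)^3R^\ell .
\end{equation}
For every multi-index $\iota$,
\begin{equation}\label{phider}
|\partial_r^\iota\phi_r(g)|\le|g|^{|\iota|}\,\Xi(g).
\end{equation}
The left and right derivatives of $\phi_r$ along unit vectors of $\mathfrak g$ are $O((1+|r|)\Xi)$. The spherical transform $\hat f(r)=\int f\phi_{-r}\,dg$ is inverted by $f=\int\hat f(r)\phi_r\,d\nu(r)$. The Plancherel density satisfies
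\begin{equation}\label{planch}
\frac{d\nu}{dr}\ll|r|^{2p}(1+|r|)^C,\qquad\frac{d\nu}{dr}=(c_G+o(1))\prod_\alpha\langle\alpha,r\rangle^2\quad(r\to0),
\end{equation}
with $c_G>0$. A \emph{symbol} is a real, even, Weyl invariant function on $\fa^*$. For a Schwartz symbol $m$, the radial function with transform $m(Rr)$ is denoted $m^R$.

A \emph{periodic kernel} is a measurable function $F:G\times G\to\R$ that is right $K$-invariant in each variable and satisfies $F(\gamma x,\gamma y)=F(x,y)$ for $\gamma\in\Gamma$. We identify it with the integral operator it defines on $L^2(X)$. A radial function $f$ is identified with the kernel $f(x^{-1}y)$. If this operator is self-adjoint, it is the Fourier multiplier with symbol $\hat f$. Put
\[
F^\#(g)=\operatorname*{ess\,sup}_{x}|F(x,xg)|,\qquad\mean F(g)=\int_{\Gamma\backslash G}F(x,xg)\,dx .
\]
Both functions are radial. We call $F$ \emph{centered} if $\mean F=0$, and we say that it has \emph{range} $L$ if $F^\#$ is supported in $\{|g|\le L\}$. Throughout $\theta=5/2$, and
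\begin{equation}\label{norm}
\|F\|_*=\int F^\#\,\Xi\,dg,\qquad\|F\|_R=\int F^\#(g)\,\Xi(g)\,(1+|g|/R)^\theta\,dg .
\end{equation}

\subsection{Outline of Proofs}

The restriction of $q_{R^2}$ to $\Gamma$ is the kernel of an operator $BB^*$, where $B:L^2(X)\to\ell^2(\Gamma)$ applies $q_{R^2/2}$ and evaluates on $\Gamma$. The operator $B^*B$ on $L^2(X)$ equals $q_{R^2}$ plus a centered kernel, and the latter is small by Theorem~\ref{decor}. So we have to understand the bottom of the spectrum of $\Delta_0+V$, where $\Delta_0=1-q_{R^2}$ and $V$ is small and periodic.

There is no spectral gap, and $V$ moves the bottom of the spectrum. We deal with this by an exact factorization
\begin{equation}\label{outline}
\Delta_0+V=\mathsf e+U^*\Delta U,
\end{equation}
where $\mathsf e\in\R$, the operator $U$ is close to the identity, and $\Delta$ is a Fourier multiplier vanishing quadratically at $r=0$. We build $U$ from Littlewood--Paley pieces. On the $j$-th piece, inverting $\Delta$ costs $4^j$ and Theorem~\ref{decor} gains $2^{-j\theta}$. As $\theta>2$, the construction is a contraction. After \eqref{outline}, the local limit theorem follows from spherical Fourier inversion near $r=0$.

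For Theorem~\ref{decor}, write the kernel of the product at $(x,y)$ as an integral over an intermediate point $z$. Suppose that $x$ and $y$, seen from $z$, define nearby points in the quotient of $G$ by some maximal parabolic subgroup. Then $z$ can be moved along a long horospherical orbit while its position relative to $x$ and $y$ hardly changes. Along this orbit $F$ averages to nearly zero. Each of the $d$ maximal parabolics fails to be usable with probability about $R/R'$, and we show that these probabilities multiply. This is where $d\ge3$ enters.

\subsection{Relation to Other Work}

We follow \cite{Kog} in reading off the limit from the inversion formula at $r=0$. Two other steps have parallels in \cite{Kog}, which builds on \cite{Bo,LV}: bound each dyadic piece by averaging over $K$, and sum the pieces using orthogonality. In \cite{Kog} the pieces are high frequencies on the boundary and the outcome is a spectral gap. Here they are low frequencies on $X$ and the outcome is \eqref{outline}.

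Factorization along a chain of projections goes back to Gohberg and Krein \cite{GK}. Removing one energy scale at a time is the principle of the spectral renormalization group \cite{BFS}. Factorized periodic operators at a spectral edge are the subject of \cite{BS} in Euclidean space. Using a long step as the small parameter is familiar from spread-out models \cite{HS}. We also use Anker's way of decomposing multipliers \cite{An2} and Margulis's thickening argument \cite{KM1}.

It was shown recently that finitely supported admissible walks on cocompact Fuchsian and Kleinian groups have singular harmonic measure \cite{KT,Ben,Bog}. Those results concern a different eigenvalue problem on the boundary, in rank one, and are not used here.

\section{Preliminary Results}\label{secprelim}

\subsection{Periodic Kernels}

\begin{lemma}\label{algebra}
For each of the norms \eqref{norm}, the periodic kernels of finite norm form a Banach algebra on which the adjoint is an isometry. For $1\le R\le R'$,
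\[
\|F\|_\op\le\|F\|_*\le\|F\|_{R'}\le\|F\|_R\le(R'/R)^\theta\|F\|_{R'} .
\]
Moreover $|\mean F|\le F^\#$, and $\mean{aFb}=a*\mean F*b$ for radial $a$ and $b$.
\end{lemma}

\begin{proof}
We have $(F_1F_2)^\#\le F_1^\#*F_2^\#$, and the weight $(1+|g|/R)^\theta$ is submultiplicative. Submultiplicativity of the norms then follows from \eqref{xi}. An absolutely convergent series $\sum F_n$ is dominated by $\sum F_n^\#$, which gives completeness. For radial $f\ge0$, \eqref{xi} gives $f*\Xi=\Xi*f=\|f\|_*\Xi$. The Schur test with weight $\Xi$ now gives the bound on $\|F\|_\op$. The last formula follows from right invariance of the measure on $\Gamma\backslash G$. The other claims are immediate from the definitions.
\end{proof}

We adjoin the identity operator to these algebras and give it norm one.

\subsection{Fourier Multipliers}

Let $\mathcal B_R$ be the set of smooth radial functions $b$ supported in $\{|g|\le R\}$ such that $b$ and its left and right derivatives along unit vectors are bounded in absolute value by $R^{-\ell}\Xi$. By \eqref{volume}, $\|b\|_R\ll1$ for $b\in\mathcal B_R$. Also $\mathcal B_R\subset(R'/R)^\ell\mathcal B_{R'}$ for $R'\ge R$.

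\begin{lemma}\label{multipliers}
Let $m$ be a Schwartz symbol, $R\ge1$ and $n\ge1$. Then $m^R=\sum_{l\ge0}b_l$ with $b_l\in C_n2^{-ln}\mathcal B_{2^lR}$, where $C_n$ depends only on $G$, $\Gamma$, $n$ and finitely many Schwartz seminorms of $m$. With the same dependence of constants,
\[
|m^R(g)|\ll R^{-\ell}(1+|g|/R)^{-n}\,\Xi(g),\qquad\|m^R\|_R\ll1 .
\]
\end{lemma}

\begin{proof}
Cut the Euclidean Fourier transform of $m$ with a smooth, rotation invariant dyadic partition of unity. This gives $m=\sum_{l\ge0}m_l$, where $m_l$ is a symbol whose Euclidean transform is supported in $\{|H|\le2^l\}$. Each Schwartz seminorm of $m_l$ decays faster than any power of $2^l$. By the Paley--Wiener theorem \cite[Chapter IV]{Hel}, $b_l=m_l^R$ is smooth and supported in $\{|g|\le2^lR\}$. By the inversion formula and \eqref{planch}, $b_l$ and its first derivatives are bounded by
\[
C\,\Xi\int|m_l(Rr)|\,(1+|r|)\,d\nu(r)\ll2^{-l(n+\ell)}R^{-\ell}\,\Xi .
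\]
The two remaining estimates follow by summing over $l$, with $n\ge3$.
\end{proof}

\subsection{Sums over the Lattice}

A function $D$ on $\Gamma$ is identified with the operator on $\ell^2(\Gamma)$ with kernel $D(\gamma^{-1}\gamma')$.

\begin{lemma}\label{lattice}
Uniformly in $R\ge1$ and $x,y\in G$,
\[
\|\beta_R\|_R\ll1,\qquad\sum_{\gamma\in\Gamma}\beta_R(x^{-1}\gamma)\beta_R(\gamma^{-1}y)\ll\beta_R(x^{-1}y).
\]
If $|D|\le\beta_R$ on $\Gamma$, then $\|D\|_\op\ll1$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{volume}, since $\theta<3$. The functions $\beta_R$ and $\Xi$ change by bounded factors under bounded left or right translations. As $\Gamma$ is cocompact, the sum is therefore $\ll\beta_R*\beta_R(g)$ with $g=x^{-1}y$. In the convolution integral, one of $|h|$ and $|h^{-1}g|$ is at least $|g|/2$. We bound the corresponding factor by $CR^{-\ell}(1+|g|/R)^{-\ell-3}$ times $\Xi$, and use $\beta_R*\Xi=\Xi*\beta_R\ll\Xi$. In the same way $\sum_{\gamma'}\beta_R(\gamma^{-1}\gamma')\Xi(\gamma')\ll\Xi(\gamma)$, so the last claim follows from the Schur test.
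\end{proof}

\subsection{Horospherical Averages}

We use exponential mixing in the following form. There is an integer $k_0\ge1$ such that for $\varphi,\psi\in C^{k_0}(\Gamma\backslash G)$ with $\int\varphi=0$, and all $g\in G$,
\begin{equation}\label{mixing}
\Big|\int_{\Gamma\backslash G}\varphi(xg)\psi(x)\,dx\Big|\ll e^{-c|g|}\,\|\varphi\|_{C^{k_0}}\|\psi\|_{C^{k_0}} .
\end{equation}
By \cite[Section 3]{KM2}, this holds once every simple factor of $G$ acts with a spectral gap on $L^2_0(\Gamma\backslash G)$. For simple $G$ that is a consequence of property (T). For general irreducible lattices see \cite[Section 1]{KS}.

\begin{lemma}\label{signed}
For every $s\ge1$ there is a signed measure $\omega$ on $\bar N$, of total variation at most $2^d$, with the following properties. It is supported on products $u$ of $d$ elements $\exp Y$ with $Y\in\operatorname{Lie}\bar N$ and $|Y|\le e^s$. In particular $\|\Ad u^{\pm1}\|\le e^{Cs}$ on its support. Furthermore:
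\begin{enumerate}[(i)]
\item If $\varphi\in C^{k_0}(\Gamma\backslash G)$ has mean zero, then for all $x$,
\[
\int\varphi(xu)\,d\omega(u)=\varphi(x)+O(e^{-cs}\|\varphi\|_{C^{k_0}}).
\]
\item For each $i$ and each continuous function $\Phi$ on $\bar N$,
\[
\Big|\int\Phi(u^{-1})\,d\omega(u)\Big|\le2^d\sup|\Phi(e^Yu')-\Phi(u')| .
\]
The supremum is over $Y\in\bar{\mathfrak n}_i$ with $|Y|\le e^{Cs}$ and $u'\in\bar N$ with $\|\Ad u'^{\pm1}\|\le e^{Cs}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $i$ and put $a_t=\exp(tH_i)$. Let $\chi$ be a smooth probability density on $\bar N_i$ supported very close to $e$. Let $Q$ be the connected subgroup whose Lie algebra is the sum of the non-negative eigenspaces of $\operatorname{ad}H_i$. Choose $u\in\bar N_i$ with law $\chi$ and, independently, $v\in Q$ with a smooth law concentrated within distance $\eps$ of $e$. Conjugation by $a_t^{-1}$ does not expand $Q$, so
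\[
\varphi(xuva_t)=\varphi(xua_t)+O(\eps\|\varphi\|_{C^1}).
\]
The point $xuv$ has a density on $\Gamma\backslash G$ with $C^{k_0}$-norm $O(\eps^{-C})$, uniformly in $x$ by compactness. We apply \eqref{mixing} and take $\eps$ to be a small power of $e^{-t}$. This gives
\[
\int\varphi(xua_t)\chi(u)\,du\ll e^{-ct}\|\varphi\|_{C^{k_0}}\qquad\text{for all }x .
\]
Let $\omega_i$ be the law of $a_t^{-1}ua_t$, where $t$ is a small fixed multiple of $s$. Then $\omega_i$ is supported on $\{\exp Y:Y\in\bar{\mathfrak n}_i,\ |Y|\le e^s\}$, and $\int\varphi(xu)\,d\omega_i(u)\ll e^{-cs}\|\varphi\|_{C^{k_0}}$ for all $x$. Put
\[
\omega=(\delta_e-\omega_1)*\dots*(\delta_e-\omega_d).
\]
For (i), expand the product. In each term other than $\delta_e$, integrate the last factor first. For (ii), the $i$-th factor produces differences $\Phi(u_1u_2)-\Phi(u_1v^{-1}u_2)$ with $v$ in the support of $\omega_i$. Now $u_1v^{-1}u_2=(u_1v^{-1}u_1^{-1})u_1u_2$, and $\bar N_i$ is normal in $\bar N$.
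\end{proof}

\section{Proof of Local Limit Theorem}\label{secllt}

In this section we assume Theorem~\ref{decor}.

\subsection{Littlewood--Paley Pieces}

Fix $R\ge1$ and put $R_j=2^jR$. Choose a smooth rotation invariant symbol $\chi$ that equals $1$ for $|r|\le1$ and $0$ for $|r|\ge2$. Define
\[
E_0=1,\qquad E_j=\chi^{R_j}\ \ (j\ge1),\qquad P_j=E_j-E_{j+1},\qquad\tilde P_j=P_{j-1}+P_j+P_{j+1},
\]
with $P_{-1}=0$. Then $P_jP_{j'}=0$ for $|j-j'|\ge2$, and $\tilde P_jP_j=P_j$. Let $\Delta_0=1-q_{R^2}$. For a self-adjoint periodic kernel $Z$ put
\[
\mathsf e(Z)=\widehat{\mean Z}(0),\qquad\Delta_Z=\Delta_0+\mean Z-\mathsf e(Z).
\]

\begin{lemma}\label{invert}
Suppose that $Z$ and $Z'$ are self-adjoint and that $\|Z\|_R$ and $\|Z'\|_R$ are below a small constant independent of $R$. Then the symbol of $\Delta_Z$ is of class $C^2$ and is $\asymp\min(1,|Rr|^2)$. For all $j\ge0$,
\[
\|\Delta_Z^{-1}P_j\|_{R_j}\ll4^j,\qquad\|(\Delta_Z^{-1}-\Delta_{Z'}^{-1})P_j\|_{R_j}\ll4^j\|Z-Z'\|_R .
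\]
\end{lemma}

\begin{proof}
The symbol of $\mean Z$ is even and bounded by $\|Z\|_R$. By \eqref{phider} it is $C^2$, with second derivatives $O(R^2\|Z\|_R)$. This gives the first claim.

Next, $\|\Delta_0^{-1}\tilde P_j\|_{R_j}\ll4^j$ by Lemma~\ref{multipliers}. Indeed, for $j\ge2$ the symbols of $4^{-j}\Delta_0^{-1}\tilde P_j$, as functions of $R_jr$, form a bounded family in $C_c^\infty(\{\frac14\le|\cdot|\le4\})$. For $j\le1$ the symbol is $1$ plus a fixed Schwartz function of $Rr$. We claim that
\[
T_j=(\mean Z-\mathsf e(Z))\,\Delta_0^{-1}\tilde P_j\qquad\text{satisfies}\qquad\|T_j\|_{R_j}\ll\|Z\|_R .
\]
For $j\le1$ this follows from Lemma~\ref{algebra}. For $j\ge2$ write $\mean Z=f_1+f_2$, where $f_1$ is the restriction to $\{|g|\le R_j\}$. Then
\[
\|f_2-\hat f_2(0)\|_{R_j}\ll2^{-j\theta}\|Z\|_R\le4^{-j}\|Z\|_R ,
\]
so Lemma~\ref{algebra} bounds the contribution of $f_2$. For $|\iota|\ge2$, \eqref{phider} gives $|\partial^\iota\hat f_1|\le R_j^{|\iota|}4^{-j}\|Z\|_R$. Since $\hat f_1$ is even, each derivative of $\hat f_1-\hat f_1(0)$ in the variable $R_jr$ is $O(4^{-j}\|Z\|_R)$ on $\{|R_jr|\le4\}$. Lemma~\ref{multipliers} now bounds the contribution of $f_1$, and the claim follows.

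Finally $\Delta_Z^{-1}P_j=\sum_{n\ge0}(-T_j)^n\Delta_0^{-1}P_j$, and $T_j$ is linear in $Z$. Both estimates follow.
\end{proof}

\subsection{Factorization}

\begin{proposition}\label{factor}
There is $\eps_2>0$, independent of $R$, with the following property. For every self-adjoint periodic kernel $V$ with $\|V\|_R\le\eps_2$ there are a self-adjoint periodic kernel $Z$, depending continuously on $V$, and an operator $U$ such that
\[
\Delta_0+V=\mathsf e(Z)+U^*\Delta_ZU,\qquad\|Z-V\|_R\ll\|V\|_R^2,\qquad\|U-1\|_*\ll\|V\|_R .
\]
\end{proposition}

\begin{proof}
Let $Z$ be self-adjoint with $\|Z\|_R$ small. Put $Z^\circ=Z-\mean Z$ and
\[
W_j=\tfrac12P_jZ^\circ(E_j+E_{j+1}),\qquad\mathcal G_j=\Delta_Z^{-1}\tilde P_j .
\]
By Theorem~\ref{decor} (Lemma~\ref{algebra} for $j=0$) and Lemma~\ref{invert},
\begin{equation}\label{pieces}
\|W_j\|_{R_j}\ll2^{-j\theta}\|Z\|_R,\qquad\|\mathcal G_j\|_{R_j}\ll4^j .
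\end{equation}
Hence $U=1+\sum_j\mathcal G_jW_j$ converges in $\|\cdot\|_*$, and $\|U-1\|_*\ll\|Z\|_R$. We have $\Delta_Z\mathcal G_jW_j=W_j$ and
\[
W_j+W_j^*=E_jZ^\circ E_j-E_{j+1}Z^\circ E_{j+1}.
\]
By Theorem~\ref{decor}, $\|E_jZ^\circ E_j\|_*\to0$, so these terms sum to $Z^\circ$. Since $P_jP_{j'}=0$ for $|j-j'|\ge2$, we obtain
\begin{equation}\label{expand}
U^*\Delta_ZU=\Delta_Z+Z^\circ+\mathcal Q(Z),\qquad\mathcal Q(Z)=\sum_{|j-j'|\le1}W_j^*\mathcal G_jW_{j'} .
\end{equation}
The kernel $\mathcal Q(Z)$ is periodic and self-adjoint. Passing from $\|\cdot\|_{R_j}$ to $\|\cdot\|_R$ costs a factor $2^{j\theta}$. So \eqref{pieces} gives
\[
\|\mathcal Q(Z)\|_R\ll\sum_j2^{j\theta}\,4^j\,2^{-2j\theta}\,\|Z\|_R^2\ll\|Z\|_R^2 ,
\]
because $\theta>2$. The $W_j$ are linear in $Z$, so the second estimate of Lemma~\ref{invert} gives in the same way
\[
\|\mathcal Q(Z)-\mathcal Q(Z')\|_R\ll(\|Z\|_R+\|Z'\|_R)\,\|Z-Z'\|_R .
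\]
For small $\eps_2$, the map $Z\mapsto V-\mathcal Q(Z)$ is therefore a contraction of the ball of radius $2\eps_2$. Its fixed point is a Lipschitz function of $V$ and has norm at most $2\|V\|_R$. For this $Z$, the right side of \eqref{expand} equals $\Delta_0+Z-\mathsf e(Z)+\mathcal Q(Z)=\Delta_0+V-\mathsf e(Z)$.
\end{proof}

\subsection{The Transition Operator}\label{sectrans}

Let $\zeta>0$ be a small constant depending only on $G$ and $\Gamma$. Choose $\eps_0$ and $R_*\ge2$ so that $\eps_0\le\zeta^2$ and $R_*^{-\theta}\le\zeta^2$, and let $\mu$ satisfy \eqref{hyp}. Let $\mathcal P$ be the operator on $\ell^2(\Gamma)$ with kernel $c_0\mu(\gamma^{-1}\gamma')$. Define $B:L^2(X)\to\ell^2(\Gamma)$ by the kernel
\[
B(\gamma,x)=q_{R^2/2}(\gamma^{-1}x)\ll\beta_R(\gamma^{-1}x).
\]
Then $BB^*$ has kernel $q_{R^2}(\gamma^{-1}\gamma')$. Hence
\[
\mathcal P=BB^*+D,\qquad D=D^*,\qquad|D|\le\zeta^2\beta_R .
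\]
By Lemma~\ref{lattice}, $\|D\|_\op\le\frac14$, and for $z\ge\frac12$ the Neumann series gives
\[
\mathcal R_z:=(z-D)^{-1}=z^{-1}+D_z,\qquad|D_z|\ll\zeta^2\beta_R .
\]
Moreover $D_z/\beta_R$ depends continuously on $z$ in the supremum norm. Put $\mathcal A(z)=B^*\mathcal R_zB$.

\begin{lemma}\label{critical}
There are $z_0\in[1-\zeta,1+\zeta]$, a multiplier $\Delta=\Delta_Z$ as in Lemma~\ref{invert}, and an operator $U$ with $\|U-1\|_*\ll\zeta$, such that
\[
1-\mathcal A(z_0)=U^*\Delta U .
\]
\end{lemma}

\begin{proof}
Consider the periodic kernel
\[
F_0(x,y)=\sum_\gamma q_1(x^{-1}\gamma)q_1(\gamma^{-1}y)-q_2(x^{-1}y).
\]
Unfolding the integral over $\Gamma\backslash G$ shows that it is centered, and $\|F_0\|_1\ll1$ by Lemma~\ref{lattice}. We have $B^*B-q_{R^2}=q_{R^2/2-1}F_0\,q_{R^2/2-1}$. For $R\ge2$ the symbols $e^{-(1/2-R^{-2})|r|^2}$ form a bounded family of Schwartz functions. Theorem~\ref{decor} therefore gives
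\begin{equation}\label{BB}
\|B^*B-q_{R^2}\|_R\ll R^{-\theta}\le\zeta^2 .
\end{equation}
Lemma~\ref{lattice} also gives $\|B^*D_zB\|_R\ll\zeta^2$. Thus for $|z-1|\le\zeta$ we have $1-\mathcal A(z)=\Delta_0+V(z)$, where $V(z)$ is continuous in $z$ and
\[
\|V(z)-(1-z^{-1})q_{R^2}\|_R\ll\zeta^2 .
\]
Apply Proposition~\ref{factor} to $V(z)$. The resulting constant $\mathsf e(Z)$ is continuous in $z$ and equals $1-z^{-1}+O(\zeta^2)$. For small $\zeta$ it changes sign on $[1-\zeta,1+\zeta]$, so it vanishes at some $z_0$.
\end{proof}

For small $\zeta$ the operator $U$ is invertible, with $\|U^{-1}-1\|_*\ll\zeta$. Put
\[
Y_0=\mathcal R_{z_0}BU^{-1},\qquad\Lambda=Y_0^*Y_0,\qquad m_0=\widehat{\mean\Lambda}(0).
\]
By \eqref{BB} and Lemma~\ref{lattice}, $\Lambda$ is a periodic kernel with $\|\Lambda-q_{R^2}\|_*\ll\zeta$. Hence $m_0\ge\frac12$. Similarly, the kernel of $Y_0$ is $y(\gamma^{-1}x)$ for a real function $y$ on $X$ with
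\begin{equation}\label{y}
|y-q_{R^2/2}|\le f_0,\qquad f_0\text{ radial},\qquad\|f_0\|_*\ll\zeta .
\end{equation}
Define
\[
\eta_0=\int_Gy(x)\,\rho_0(x)1\,dx .
\]
For radial $f$, the function $\int f(x)\rho_0(x)1\,dx$ is constant and equal to $\int f\,\Xi$. So by \eqref{y} the integral defining $\eta_0$ converges uniformly on $\Omega$. Thus $\eta_0$ is continuous, and $|\eta_0-1|\le\frac12$ once $\zeta$ is small. We now fix $\zeta$. In the rest of Section~\ref{secllt}, constants may depend on $\mu$.

\subsection{The Edge of the Spectrum}

Put $\mathcal H=z_0-\mathcal P$ and $Y=m_0^{-1/2}Y_0$. For a bounded Borel function $f$ on $[0,\infty)$ with compact support, and $\eps>0$, let
\[
\mathcal S_\eps(f)=Yf\big(\Delta/(m_0\eps)\big)Y^* .
\]
Here $o(1)$ denotes an operator whose norm tends to zero as $\eps\to0$.

\begin{lemma}\label{normconv}
We have $\mathcal H\ge0$, and $f(\mathcal H/\eps)=\mathcal S_\eps(f)+o(1)$ for all $f\in C_c([0,\infty))$. Moreover, $\Phi_\eps=(1+\Delta/(m_0\eps))^{-1}$ satisfies
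\begin{equation}\label{homog}
\Phi_\eps^{1/2}(Y^*Y-1)\Phi_\eps^{1/2}=o(1).
\end{equation}
\end{lemma}

\begin{proof}
We first check that $\|E_j(\Lambda-m_0)E_j\|_\op\to0$ as $j\to\infty$. For $\mean\Lambda-m_0$ this holds because its symbol is continuous and vanishes at $0$. The kernel $\Lambda-\mean\Lambda$ is a limit in $\|\cdot\|_*$ of its truncations to finite range. These are centered, so Theorem~\ref{decor} applies to them. For fixed $j$ we have $\Phi_\eps^{1/2}(1-E_j)=o(1)$ by Lemma~\ref{invert}. This proves \eqref{homog}.

Let $z=z_0+\eps$. Since $\mathcal R_{z_0}-\mathcal R_z=\eps\mathcal R_{z_0}^2+O(\eps^2)$, Lemma~\ref{critical} and \eqref{homog} give
\begin{align*}
1-\mathcal A(z)&=U^*\big(\Delta+\eps\Lambda+O(\eps^2)\big)U\\
&=U^*(\Delta+\eps m_0)^{1/2}\,(1+o(1))\,(\Delta+\eps m_0)^{1/2}U .
\end{align*}
For small $\eps$ this operator is positive and invertible. Hence $\|\mathcal R_z^{1/2}B\|_\op<1$, so $z-\mathcal P=\mathcal R_z^{-1}-BB^*$ is positive and invertible. Letting $\eps\to0$ shows $\mathcal H\ge0$. The identity
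\[
(z-\mathcal P)^{-1}=\mathcal R_z+\mathcal R_zB\,(1-\mathcal A(z))^{-1}B^*\mathcal R_z
\]
now gives $(1+\mathcal H/\eps)^{-1}=Y\Phi_\eps Y^*+o(1)$. By \eqref{homog} and induction,
\[
(1+\mathcal H/\eps)^{-n}=Y\Phi_\eps^nY^*+o(1)\qquad\text{for each }n\ge1 .
\]
Every $f\in C_c([0,\infty))$ is a uniform limit of linear combinations of the functions $(1+t)^{-n}$, $n\ge1$. The lemma follows.
\end{proof}

All these operators on $\ell^2(\Gamma)$ commute with left translations. They therefore lie in a finite von Neumann algebra with trace $\tr S=S(e,e)$, and $|S(e,\gamma)|\le\tr|S|$.

By Lemma~\ref{invert}, $\hat\Delta(r)=\mathsf q(r)+o(|r|^2)$ for a positive definite quadratic form $\mathsf q$. Put
\[
\psi_0(\gamma)=\langle\rho_0(\gamma)\eta_0,\eta_0\rangle,\qquad I(f)=\frac{c_G}{m_0}\int_{\fa^*}f\big(\mathsf q(r)/m_0\big)\prod_\alpha\langle\alpha,r\rangle^2\,dr .
\]

\begin{proposition}\label{edge}
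We have $\tr1_{[0,t]}(\mathcal H)\ll t^{\ell/2}$ for all $t>0$. For $f\in C_c([0,\infty))$ and $\gamma\in\Gamma$,
\[
\lim_{\eps\to0}\eps^{-\ell/2}f(\mathcal H/\eps)(e,\gamma)=I(f)\,\psi_0(\gamma).
\]
\end{proposition}

\begin{proof}
For $f$ bounded with compact support and $\eps$ small, Fourier inversion gives
\[
\mathcal S_\eps(f)(e,\gamma)=\frac1{m_0}\iint y(x)y(x')\int_{\fa^*}f\Big(\frac{\hat\Delta(r)}{m_0\eps}\Big)\phi_r(x^{-1}\gamma x')\,d\nu(r)\,dx\,dx' .
\]
The inner integral is supported on $|r|\ll_f\sqrt\eps$. By \eqref{planch} it is $O_f(\eps^{\ell/2}\,\Xi(x^{-1}\gamma x'))$. If $f$ is continuous, the substitution $r\mapsto\sqrt\eps\,r$ shows that $\eps^{-\ell/2}$ times this integral tends to $m_0I(f)\,\Xi(x^{-1}\gamma x')$. By \eqref{y} and \eqref{xi}, the function $y(x)y(x')\Xi(x^{-1}\gamma x')$ is integrable, and its integral is $\psi_0(\gamma)$. We conclude that
\begin{equation}\label{model}
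\tr\mathcal S_\eps(f)\ll_f\eps^{\ell/2},\qquad\eps^{-\ell/2}\mathcal S_\eps(f)(e,\gamma)\to I(f)\psi_0(\gamma),
\end{equation}
the second statement for continuous $f$.

Take a continuous $f\ge0$ equal to $1$ on $[0,1]$, and let $\Pi=1_{[0,\eps]}(\mathcal H)$. By Lemma~\ref{normconv}, $\Pi\mathcal S_\eps(f)\Pi\ge\frac12\Pi$ for small $\eps$. Hence $\tr\Pi\le2\tr\mathcal S_\eps(f)\ll\eps^{\ell/2}$. This proves the first claim for small $t$, and for other $t$ it is trivial.

Now let $f$ be real, continuous and supported in $[0,t]$. By the first claim, the support projection of $f(\mathcal H/\eps)$ has trace $O_f(\eps^{\ell/2})$. By \eqref{homog}, $Y$ is an isometry up to $o(1)$ on the range of $1_{[0,t]}(\Delta/(m_0\eps))$. So for small $\eps$ the support projection of $\mathcal S_\eps(f)$ is at most $2\mathcal S_\eps(1_{[0,t]})$, whose trace is $O_f(\eps^{\ell/2})$ by \eqref{model}. Thus $f(\mathcal H/\eps)-\mathcal S_\eps(f)$ has norm $o(1)$ and a support projection of trace $O_f(\eps^{\ell/2})$. Its trace norm is therefore $o(\eps^{\ell/2})$, and \eqref{model} completes the proof.
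\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{examples}}

\begin{proof}[Proof of Theorem~\ref{main}]
The spectrum of $\mathcal P=BB^*+D$ lies in $[-\frac14,z_0]$ and $z_0\ge\frac12$. So the negative spectrum contributes at most $2^{-n}$ to the entries of $z_0^{-n}\mathcal P^n$. With $\eps=z_0/n$, the rest equals $f_n(\mathcal H/\eps)$, where $f_n(t)=\max(1-t/n,0)^n$. We have $f_n(t)\le e^{-t}$, and $f_n(t)\to e^{-t}$ uniformly.

By the first part of Proposition~\ref{edge}, the spectrum of $\mathcal H/\eps$ above an integer $T$ contributes at most $C\eps^{\ell/2}\sum_{j\ge T}e^{-j}(j+1)^{\ell/2}$ to any entry. On a bounded interval, the same bound allows us to replace $f_n$ by $e^{-t}$ with error $o(\eps^{\ell/2})$. Insert a continuous cutoff at $T$, apply the second part of Proposition~\ref{edge}, and let $T\to\infty$. We obtain
\[
\lim_{n\to\infty}(n/z_0)^{\ell/2}\,z_0^{-n}\,\mathcal P^n(e,\gamma)=I(e^{-t})\,\psi_0(\gamma).
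\]
The right side is positive because $\psi_0\ge\frac14\Xi$. Since $\mathcal P^n(e,\gamma)=c_0^n\mu^{*n}(\gamma)$ and $\sigma=\lim\mu^{*2n}(e)^{1/2n}$, we get $\sigma=z_0/c_0$. This proves \eqref{LLT}.

Finally, let $n\to\infty$ in $\mu^{*(n+1)}=\mu*\mu^{*n}$. This gives $\mu*\psi_0=\sigma\psi_0$, which says that $\rho_0(\mu)\eta_0-\sigma\eta_0$ is orthogonal to every $\rho_0(\gamma)\eta_0$. It is also a finite linear combination of these vectors, so it vanishes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{examples}]
By Lemma~\ref{multipliers}, $q_{R^2}(g)\ll(1+|g|/R)^{-1}\beta_R(g)$, with a constant independent of $R$. So the function in the statement differs from $q_{R^2}$ by $O((\eps_1+A^{-1})\beta_R)$. Choosing $\eps_1$ small and $A$ large gives \eqref{hyp}. For the last claim take $R=t/A$ and recall that $q_{R^2}>0$.
\end{proof}

\section{Decorrelation at Low Frequencies}\label{secdecor}

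This section does not use Section~\ref{secllt}.

\subsection{Flags Far Apart in Every Maximal Quotient}

For $\tau\ge1$ let
\[
K(\tau)=\{k\in K:\dist(k,K_i)>e^{-\tau}\text{ for all }i=1,\dots,d\}.
\]
The next lemma shows that restricting the product formula in \eqref{xi} to $K(\tau)$ gains a factor $\tau/R$ for each simple root.

\begin{lemma}\label{far}
Let $1\le\tau\le R$ and let $H,H'\in\fa^+$ have norm at most $3R$. Then
\[
\int_{K(\tau)}\Xi(e^{H'}ke^{-H})\,dk\ll(\tau/R)^d\,R^{2p}\,e^{-\delta(H+H')}.
\]
\end{lemma}

\begin{proof}
Choose a reduced expression of the longest Weyl element, with simple roots $\alpha_{i_1},\dots,\alpha_{i_p}$. Represent its factors by elements $w_j\in K$ of the corresponding rank one subgroups, and put $w_0=w_1\cdots w_p$. Conjugation by $w_0$ permutes the groups $K_i$. So $K(\tau)$ is invariant under this conjugation, and also under left and right multiplication by $M$.

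Let $v$ be a unit vector spanning $\wedge^{\dim N}\operatorname{Lie}N$ inside $\wedge^{\dim N}\mathfrak g$, and put $\Theta(g)=|\langle gv,v\rangle|$. Then
\[
\Theta(g)\le e^{2\delta(\kappa(g))},\qquad\Theta(\kk(\bar n))=e^{-2\delta(\hh(\bar n))}\quad(\bar n\in\bar N).
\]
Write $e^{-H}=w_0e^{H^*}w_0^{-1}$, where $H^*\in\fa^+$ and $\delta(H^*)=\delta(H)$. For $g=e^{H'}ke^{-H}$ we get
\[
e^{2\delta(\kappa(g))}\ge\Theta(e^{H'}kw_0e^{H^*})=e^{2\delta(H+H')}\,\Theta(kw_0).
\]
Put $\eps=1/R$. By \eqref{anker}, and since $\delta(\kappa(g))\ge0$,
\[
\Xi(g)\ll R^pe^{-(1-\eps)\delta(\kappa(g))}\ll R^pe^{-\delta(H+H')}\,\Theta(kw_0)^{-(1-\eps)/2}.
\]
Up to a constant, $\bar n\mapsto\kk(\bar n)M$ carries $e^{-2\delta(\hh(\bar n))}d\bar n$ to the invariant measure on $K/M$. Substituting $k\mapsto kw_0^{-1}$ and using the invariance of $K(\tau)$, we see that it suffices to prove
\begin{equation}\label{GKbound}
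\int_{\bar N}f(w_0\bar n)\,d\bar n\ll\tau^dR^{p-d},\qquad\text{where }f(g)=1_{K(\tau)}(\kk(g))\,e^{-(1+\eps)\delta(\hh(g))}.
\end{equation}

The left side is the standard intertwining integral, with parameter $\eps\delta$, applied to $f$. We use its factorization into rank one integrals, due to Gindikin--Karpelevich and Schiffmann (see \cite[Chapter VII]{Kna}). Up to a constant it gives
\[
\int_{\bar N}f(w_0\bar n)\,d\bar n=\int f(k_1\cdots k_p)\,d\nu_1(k_1)\cdots d\nu_p(k_p).
\]
Here $\nu_j$ is the image of the measure $e^{-(\delta+\eps\delta_j)(\hh(\bar n))}d\bar n$ on $\exp(\mathfrak g_{-\alpha_{i_j}}+\mathfrak g_{-2\alpha_{i_j}})$ under $\bar n\mapsto w_j\kk(\bar n)$. The form $\delta_j=w_{j+1}\cdots w_p\,\delta$ satisfies $\langle\delta_j,\alpha_{i_j}\rangle>0$.

Let $\|\bar n\|$ be a homogeneous norm on this nilpotent group and let $Q$ be its homogeneous dimension. The explicit rank one Iwasawa decomposition \cite[Chapter IV, \S6]{Hel} shows that $\hh(\bar n)$ is a non-negative multiple of the coroot of $\alpha_{i_j}$, and that
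\[
e^{\delta(\hh(\bar n))}\asymp(1+\|\bar n\|)^Q,\qquad\dist(w_j\kk(\bar n),M)\ll(1+\|\bar n\|)^{-c}.
\]
So the density defining $\nu_j$ is $O((1+\|\bar n\|)^{-Q-c\eps})$. Hence $\nu_j$ has total mass $O(R)$, and it gives mass $O(\tau)$ to the set $\{k:\dist(k,M)>e^{-\tau}/p\}$.

The measure $\nu_j$ is supported in $K_i$ whenever $i\ne i_j$, and $\dist$ is bi-invariant on $K$. Therefore, if $k_1\cdots k_p\in K(\tau)$, then for each $i$ there is $j$ with $i_j=i$ and $\dist(k_j,M)>e^{-\tau}/p$. These are $d$ distinct indices $j$, and they can be chosen in boundedly many ways. This proves \eqref{GKbound}.
\end{proof}

\subsection{Kernels of Finite Range}

\begin{proposition}\label{finite}
Let $1\le L\le R$ and $L'=L+\log R$. If $F$ is a centered periodic kernel of range $L$ and $a,b\in\mathcal B_R$, then
\[
\|aFb\|_*\ll(L'/R)^3\,\|F\|_* .
\]
\end{proposition}

\begin{proof}
Normalize $\|F\|_*=1$. Put $s=C_1L'$ and $\tau=C_2s$, where $C_1\ge3$ and $C_2\geq1$ are large constants to be chosen in this order. The constants $C$ and $c$ in exponents below do not depend on them. We may assume $2\tau\le R$, since otherwise Lemma~\ref{algebra} gives the claim. Put
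\[
\tilde\beta=R^{-\ell}\,\Xi\,1_{\{|g|\le3R\}},\qquad b^\vee(g)=b(g^{-1}),
\]
and note that $b^\vee\in\mathcal B_R$. Let $\omega$ be the measure from Lemma~\ref{signed} with parameter $s$.

\medskip
\emph{Step 1: Smoothing.} Choose a smooth radial probability density $\chi$ supported in $\{|g|\le R^{-3}\}$, whose derivatives up to order $k_0$ are $O(R^C)$. The derivative bounds in the definition of $\mathcal B_R$ give $\|a*\chi-a\|_*+\|\chi*b-b\|_*\ll R^{-3}$. So it suffices to estimate $aF'b$, where $F'=\chi F\chi$.

The kernel $F'$ is smooth and centered. It is dominated by the radial function $f=\chi*F^\#*\chi$, which is supported in $\{|h|\le L+2\}$ and has $\|f\|_*\le1$. For such $h$, the function $\varphi_h(x)=F'(x,xh)$ on $\Gamma\backslash G$ has mean zero. Since $\int F^\#\le e^{CL}$ and $\|\Ad h^{\pm1}\|\le e^{CL}$, we have
\[
\|\varphi_h\|_{C^{k_0}}\le e^{CL'} .
\]
Fix $x,y\in G$. In Cartan coordinates around $x$,
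\begin{equation}\label{cartan}
aF'b(x,y)=\int_{\fa^+}a(e^H)J(H)\int_G\mathcal I(H,h)\,dh\,dH,
\end{equation}
where
\[
\mathcal I(H,h)=\int_K\varphi_h(xke^H)\,b^\vee(g_kh)\,dk,\qquad g_k=y^{-1}xke^H .
\]
By \eqref{xi}, for every $g\in G$,
\begin{equation}\label{hint}
\int_Gf(h)\,|b^\vee(gh)|\,dh\le\tilde\beta(g).
\end{equation}

\medskip
\emph{Step 2: Rotations that act like horospherical translations.} Call $H\in\fa^+$ \emph{regular} if $\alpha_i(H)\ge2\tau$ for all $i$. Let $H$ be regular and let $u$ be in the support of $\omega$. Then $\bar n=e^Hue^{-H}$ lies within $e^{Cs-2\tau}$ of $e$. Write $\bar n=k_uv$ with $k_u\in K$ and $v\in\exp(\fa)N$. The element $v$ is also within $e^{Cs-2\tau}$ of $e$. So is $v'=e^{-H}ve^H$, because conjugation by $e^{-H}$ does not expand $\exp(\fa)N$. We have $k_ue^H=e^Huv'^{-1}$ and $k_u^{-1}e^H=e^Hv'u^{-1}$. Hence
\begin{equation}\label{moves}
k_u^{\pm1}e^H=e^Hu^{\pm1}\xi_\pm,\qquad\dist(\xi_\pm,e)\le e^{Cs-2\tau},
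\end{equation}
where $\xi_\pm$ depend on $u$ and $H$.

\medskip
\emph{Step 3: Good elements.} Call $g\in G$ \emph{$t$-good} if for some $i$ we can write
\[
g=g'\xi,\qquad\dist(\xi,e)\le e^{-t},\qquad\big\|\Ad g'|_{\bar{\mathfrak n}_i}\big\|\le e^{-t}.
\]
This notion is invariant under left multiplication by $K$. For $C_2$ large it has the following properties.
\begin{enumerate}[(a)]
\item If $g$ is $2\tau$-good and $u,\xi_+$ are as in \eqref{moves}, then $gu\xi_+$ is $\tau$-good.
\item If $H'$ is regular and $k\notin K(2\tau)$, then $e^{H'}k$ is $2\tau$-good.
\item If $g$ is $\tau$-good and $|h|\le L+2$, then
\[
\Big|\int b^\vee(gu^{-1}\xi_-h)\,d\omega(u)\Big|\le e^{Cs-\tau}\tilde\beta(g).
\]
\end{enumerate}
For (a), write $gu\xi_+=(g'u)(u^{-1}\xi u\,\xi_+)$ and recall that $\Ad u$ preserves $\bar{\mathfrak n}_i$. For (b), write $k=k'\xi$ with $k'\in K_i$ and $\dist(\xi,e)\le e^{-2\tau}$. Then $\Ad k'$ preserves $\bar{\mathfrak n}_i$, and $\Ad e^{H'}$ contracts it by at least $e^{-\alpha_i(H')}$.

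For (c), we have $gu^{-1}\xi_-h=g'u^{-1}h\xi'$ with $\dist(\xi',e)\le e^{Cs-\tau}$. By the bound on the right derivatives of $b^\vee$ and by \eqref{xi}, dropping $\xi'$ costs at most $e^{Cs-\tau}\tilde\beta(g)$. Now apply Lemma~\ref{signed}(ii) to $\Phi(u)=b^\vee(g'uh)$. For $Y$ and $u'$ as in that lemma,
\[
g'e^Yu'h=\exp(\Ad(g')Y)\,g'u'h,\qquad|\Ad(g')Y|\le e^{Cs-\tau}.
\]
The bound on the left derivatives of $b^\vee$ gives $|\Phi(e^Yu')-\Phi(u')|\le e^{Cs-\tau}\tilde\beta(g)$. In both estimates the terms vanish unless $|g|\le R+Cs\le3R$. This proves (c).

\medskip
\emph{Step 4: Cancellation.} Let $H$ be regular and $|h|\le L+2$. By Lemma~\ref{signed}(i) and \eqref{moves},
\[
\varphi_h(xke^H)=\int\varphi_h(xkk_ue^H)\,d\omega(u)+O(\mathcal E),\qquad\mathcal E=e^{CL'}(e^{-cs}+e^{Cs-\tau}).
\]
Insert this into $\mathcal I(H,h)$ and substitute $k\mapsto kk_u^{-1}$. We obtain
\[
\mathcal I(H,h)=\int_K\varphi_h(xke^H)\int b^\vee(g_{kk_u^{-1}}h)\,d\omega(u)\,dk+O\Big(\mathcal E\int_K\tilde\beta(g_k)\,dk\Big),
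\]
after increasing the constant $C$ in $\mathcal E$. By \eqref{moves}, $g_{kk_u^{-1}}=g_ku^{-1}\xi_-$. So by (c), those $k$ for which $g_k$ is $\tau$-good contribute another error of the same form. This form is preserved by integration over $|h|\le L+2$. We now choose $C_1$, and then $C_2$, so that the final value of $\mathcal E$ is at most $R^{-3}$.

For the remaining $k$, bound $|\varphi_h|$ by $f(h)$ and undo the substitution. Let $1_{\rm bad}$ be the indicator function of the elements that are not $2\tau$-good. Since $g_{kk_u}=g_ku\xi_+$, property (a) shows that these $k$ contribute at most
\[
2^df(h)\int_K1_{\rm bad}(g_k)\,|b^\vee(g_kh)|\,dk .
\]
For $H$ that is not regular we simply use $|\mathcal I(H,h)|\le f(h)\int_K|b^\vee(g_kh)|\,dk$. Let $1_{\rm irr}$ be the indicator function of such $H$. By \eqref{cartan} and \eqref{hint}, $|aF'b(x,y)|\ll\Psi(y^{-1}x)$, where
\[
\Psi(g)=\int_{\fa^+}\tilde\beta(e^H)J(H)\int_K\big(R^{-3}+1_{\rm irr}(H)+1_{\rm bad}(gke^H)\big)\,\tilde\beta(gke^H)\,dk\,dH .
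\]

\medskip
\emph{Step 5: The size of $\Psi$.} The function $\Psi$ is radial. Substituting $g\mapsto ge^{-H}k^{-1}$ gives
\[
\|\Psi\|_*=\int_{\fa^+}\tilde\beta(e^H)J(H)\int_G\big(R^{-3}+1_{\rm irr}(H)+1_{\rm bad}(g)\big)\,\tilde\beta(g)\,\Xi(ge^{-H})\,dg\,dH .
\]
By \eqref{xi} and \eqref{volume}, the first two terms contribute $O((\tau/R)^3)$. In the third, write $g=k'e^{H'}k$. By (b), if $g$ is not $2\tau$-good, then $H'$ is not regular or $k\in K(2\tau)$. The first case again contributes $O((\tau/R)^3)$ by \eqref{xi} and \eqref{volume}. By Lemma~\ref{far}, the second contributes
\[
\ll(\tau/R)^dR^{2p}\Big(\int_{\fa^+}\tilde\beta(e^H)J(H)e^{-\delta(H)}\,dH\Big)^2\ll(\tau/R)^d ,
\]
since the integral is $O(R^{p+d-\ell})=O(R^{-p})$ by \eqref{anker}. As $d\ge3$ and $\tau\ll L'$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{decor}}

Write $F=\sum_{j\ge0}F_j$, where $F_0$ is the restriction of $F$ to $|x^{-1}y|\le R$ and $F_j$ is its restriction to $2^{j-1}R<|x^{-1}y|\le2^jR$. Each $F_j$ is centered, and $\sum_j2^{j\theta}\|F_j\|_*\ll\|F\|_R$. So it suffices to prove, for centered $F$ of range $L\ge1$, that
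\begin{equation}\label{last}
\|m_1^{R'}Fm_2^{R'}\|_{R'}\ll(L/R')^\theta\,\|F\|_* .
\end{equation}
Here constants may depend on finitely many seminorms of $m_1$ and $m_2$.

If $L\ge R'$, then $\|F\|_{R'}\ll(L/R')^\theta\|F\|_*$, and \eqref{last} follows from Lemmas~\ref{algebra} and~\ref{multipliers}.

Let $L<R'$. Expand $m_1^{R'}=\sum a_l$ and $m_2^{R'}=\sum b_{l'}$ by Lemma~\ref{multipliers}, with $n=2\ell+4$. Fix $l$ and $l'$, and put $l''=\max(l,l')$ and $R''=2^{l''}R'$. Then
\[
a_l\in C2^{-ln}2^{\ell l''}\mathcal B_{R''},\qquad b_{l'}\in C2^{-l'n}2^{\ell l''}\mathcal B_{R''},
\]
and $a_lFb_{l'}$ has range $3R''$. Since $\theta<3$ and $L\ge1$,
\[
\Big(\frac{L+\log R''}{R''}\Big)^3\ll\Big(\frac L{R''}\Big)^\theta .
\]
Passing from $\|\cdot\|_*$ to $\|\cdot\|_{R'}$ costs a factor $O(2^{\theta l''})$ for a kernel of range $3R''$. Proposition~\ref{finite} therefore gives
\[
\|a_lFb_{l'}\|_{R'}\ll2^{-n(l+l')}\,2^{2\ell l''}\,(L/R')^\theta\,\|F\|_* .
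\]
Summing over $l$ and $l'$ proves \eqref{last}, and with it Theorem~\ref{decor}. \qed

\end{document}
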